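\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{exam}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\FF}{\mathcal F}
\newcommand{\YY}{\mathcal Y}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1.}\ }
\newcommand{\done}{\hfill$\Box$\medskip}

\title{The strong maximum principle for two singular solutions:\\
hypersurfaces stationary for elliptic integrands}
\author{Claude}
\date{Autonomous unpublished manuscript}

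\begin{document}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Caffarelli, Li and Nirenberg \cite[Theorem 3.1]{CLN} proved the following strong maximum principle. Let the operator be elliptic and of class $C^1$, with no uniformity assumed. If a lower semicontinuous viscosity supersolution lies above a $C^2$ solution and touches it, then the two coincide. The proof builds a barrier on the second solution, which therefore has to be smooth.

\medskip
\noindent\underline{Question}. Does the strong maximum principle hold when both solutions are singular?
\medskip

A central case is that of hypersurfaces in $\R^n$ which are stationary for an elliptic parametric integral
\[
\int_\Sigma\Phi(x,\nu)\,d\HH^{n-1}.
\]
Here even minimizers can be singular, as soon as $n\ge4$ \cite{Mo}. For the area integrand the answer is yes. This is due to Simon \cite{S2} for minimizers, and to Ilmanen \cite{I} and Wickramasekera \cite{W} for stationary hypersurfaces. Their proofs pass to tangent cones, and so depend on the monotonicity formula, which is not available for other integrands \cite{A}.

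For general $\Phi$, Solomon and White \cite{SW} proved the principle when one of the two hypersurfaces is smooth. When both are singular it has, as far as we know, remained open, even for two minimizers. For instance, the continuity of functions of least $\Phi$-gradient is obtained in \cite{JMN} only for $n\le3$, where minimizing hypersurfaces are smooth.

In this paper we prove the principle for every smooth even elliptic integrand, in every dimension. The main result, Theorem \ref{main}, is a theorem on removable singularities. It says that two closed sets which are subsolutions in the viscosity sense cannot meet only along a set $Z$ with $\HH^{n-3}(Z)<\infty$, provided the boundary of one of them has Euclidean area growth at $Z$. Neither set is assumed to be regular, stable or minimizing. Example \ref{cones} shows that this is false for elliptic curvature equations which are not variational.

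The proof uses no tangent cones. It has three ingredients.

The first is to fill the space between the two sets by a stationary graph in $\R^{n+1}$, of height $0$ on one set and $1$ on the other. If the sets met, the gradient would have to blow up at $Z$. We show that $Z$ is removable for the gradient estimate. As in the classical estimates \cite{BDM,S1}, we work with the vertical component of the normal to the graph.

The second replaces the Sobolev inequality. The graph does not minimize across the two sets, but it is stable. We show that a stable hypersurface satisfies a Faber--Krahn inequality, by applying the Alexandrov--Bakelman--Pucci method, in the form given to it by Cabr\'e \cite{C} and Brendle \cite{B}, to the square of a suitable eigenfunction.

The third is a boundary estimate for stationary graphs at an arbitrary viscosity subsolution. The distance from one hypersurface, restricted to the other, is also the basic quantity in \cite{S2,I}. We prove that it satisfies a Caccioppoli inequality on the graph.

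Section 1 contains the main theorem and reduces it to two propositions, which are proved in sections 2 and 3. In section 4 we deduce that the $C^2$ solution in \cite{CLN} may be replaced by a singular stationary hypersurface. We also obtain Simon's theorem for all $\Phi$, the connectedness of regular sets, and the continuity of functions of least $\Phi$-gradient in all dimensions. Parabolic equations are not treated.

\section{Removable contact sets}

\subsection{Statement}

Let $n\ge3$ and let $\Omega\subset\R^n$ be open. We write $B_r(x)$ for balls in $\R^n$ and $\BB_r(X)$ for balls in $\R^{n+1}$. The integrand $\Phi(x,p)$ is smooth and positive on $\Omega\times(\R^n\setminus\{0\})$, and
\[
\Phi(x,tp)=|t|\,\Phi(x,p)\ \ (t\ne0),\qquad \Phi_{pp}(x,p)\ \mbox{is positive definite on } p^\perp .
\]
Since $\Phi$ may depend on $x$, our local results hold on Riemannian manifolds as well. If $\nabla\varphi\ne0$, the $\Phi$-mean curvature of the level sets of $\varphi$ is
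\[
H[\varphi]:=\dv\Phi_p(x,\nabla\varphi).
\]
A smooth hypersurface is \emph{stationary} if its $\Phi$-mean curvature vanishes.

\begin{definition}
A relatively closed subset $K$ of an open set $O\subset\Omega$ is a subsolution in $O$ if $H[\varphi](y)\le0$ whenever $y\in K$, $\varphi$ is $C^2$ near $y$, $\nabla\varphi(y)\ne0$, and $\varphi|_K$ has a local maximum at $y$.
\end{definition}

A relatively closed smooth stationary hypersurface is a subsolution, by comparison of second fundamental forms. So is the support of any varifold of codimension one which is stationary for $\Phi$; see \cite{SW}.

\begin{thm}\label{main}
Let $Z\subset\Omega$ be relatively closed with $\HH^{n-3}(Z)<\infty$, and let $K_1,K_2$ be disjoint subsolutions in $\Omega\setminus Z$. Assume that, for some constants $C_0,r_0>0$,
\begin{equation}\label{growth}
\HH^{n-1}(\partial K_1\cap B_r(x))\le C_0r^{n-1}\qquad\mbox{for } x\in Z,\ 0<r<r_0,
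\end{equation}
where $\partial K_1$ is the boundary relative to $\Omega\setminus Z$. Then the closures of $K_1$ and $K_2$ in $\Omega$ are disjoint.
\end{thm}

\begin{rem}
Two crossing hyperplanes show that $n-3$ cannot be replaced by $n-2$. For integral varifolds stationary for area, (\ref{growth}) is automatic, and $\HH^{n-2}(Z)=0$ suffices \cite{W}. For general $\Phi$ we do not know whether either improvement is possible.
\end{rem}

The variational structure cannot be dropped.

\begin{exam}\label{cones}
Write $x=(x',x'')\in\R^2\times\R^2$, and let $\Sigma_s=\{|x'|=s|x''|\}$. Away from $0$ the normal satisfies $|\nu''|=s|\nu'|$. The second fundamental form $A$ has eigenvalues proportional to $1,-s^2,0$, in the direction of rotation of $x'$, that of $x''$, and the radial direction. Let $\theta(\nu)$ be smooth, positive and even on the unit sphere, and equal to $|\nu''|^2/|\nu'|^2$ where $1\le|\nu''|/|\nu'|\le2$. Then $\Sigma_1$ and $\Sigma_2$ both solve the uniformly elliptic curvature equation
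\[
\tr\big(\operatorname{diag}(\theta,\theta,1,1)\,A\big)=0 .
\]
They are viscosity solutions at the vertex too, since no $C^2$ hypersurface touches them there from one side. They meet only at the vertex.
\end{exam}

\subsection{Graphs in one more dimension}

Fix a ball $B\Subset\Omega$. Unless otherwise stated, $c$ and $C$ are positive constants depending only on $n$, $\Phi$ and $B$. Points of $B\times\R$ are written $X=(x,z)$, and covectors $P=(p,q)$.

Choose $\epsilon_1>0$ with $\epsilon_1|p|\le\Phi/2$ over $B$. Let $\mu$ be a smooth convex function with $\mu(s)=1$ for $s\le3/4$ and $\mu(s)=s$ for $s\ge5/4$. Put
\[
\Psi_1=\sqrt{\Phi^2+q^2},\qquad \Psi_2=\sqrt{\epsilon_1^2|p|^2+4q^2},\qquad \Psi=\Psi_1\,\mu(\Psi_2/\Psi_1).
\]
The function $(a,b)\mapsto a\mu(b/a)$ is convex and nondecreasing in each variable, and $\Psi=\Psi_2$ near $p=0$. Hence $\Psi(x,P)$ is a smooth elliptic integrand on $B\times\R$. It is independent of $z$, even in $p$ and in $q$, and
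\begin{equation}\label{psi}
\Psi=\sqrt{\Phi^2+q^2}\qquad\mbox{for } |q|\le c_0|p|,
\end{equation}
with some $c_0>0$. By ellipticity,
\begin{equation}\label{ell}
\Psi(x,e)-\Psi_P(x,\nu)\cdot e\ge c|e-\nu|^2\qquad\mbox{for unit vectors } e,\nu .
\end{equation}

Let $F(x,p)=\Psi(x,p,-1)$ and $\FF(u)=\int F(x,\nabla u)\,dx$. The graph of a smooth function $u$ has unit normal $\nu=(\nabla u,-1)/W$, where $W=\sqrt{1+|\nabla u|^2}$. It is stationary for $\Psi$ exactly when
\begin{equation}\label{eq}
\dv Y=0,\qquad Y:=F_p(x,\nabla u).
\end{equation}
By homogeneity and convexity,
\begin{equation}\label{Y}
|Y|\le C,\qquad Y\cdot\nabla u\ge cW-C .
\end{equation}
On any oriented hypersurface in $B\times\R$ we put $w:=-\nu_{n+1}$. On a graph, $w=1/W$.

For bounded $u\in BV$, $\FF(u)$ denotes the $\Psi$-perimeter of the subgraph. We use the following standard facts; the proofs for area in \cite{G} rest only on convexity and on the independence of $z$. The functional $\FF$ is lower semicontinuous, does not increase under truncation by constants, and satisfies
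\[
\FF(\min\{u,v\})+\FF(\max\{u,v\})\le\FF(u)+\FF(v).
\]
The subgraph of a local minimizer of $\FF$ is a local minimizer of the $\Psi$-perimeter. A uniformly bounded sequence of local minimizers has a subsequence converging a.e.\ to a local minimizer.

We also use the regularity theorem of Schoen, Simon and Almgren \cite{SSA}. \emph{The boundary of a local minimizer of a smooth elliptic perimeter in $\R^m$ is a smooth stationary hypersurface outside a closed set of zero $\HH^{m-3}$ measure. Its area in small balls of radius $r$ centered on it is comparable to $r^{m-1}$.} The boundary is understood as the support of the perimeter measure.

The proof of Theorem \ref{main} rests on the next three statements.

\begin{prop}\label{rem}
Let $O\subset B\times\R$ be open, and let $S\subset O$ be relatively closed with $\HH^{n-2}(S)<\infty$. Let $M$ be a smooth $\Psi$-stationary hypersurface, relatively closed in $O\setminus S$, on which $w>0$. Assume that $r^{-n}\HH^n(M\cap\BB_r(X))$ is bounded for small $r$, locally uniformly in $X\in S$. Then $\inf_{M\cap O'}w>0$ for every $O'\Subset O$.
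\end{prop}

\begin{cor}\label{smooth}
A bounded local minimizer of $\FF$ in an open subset of $B$ is a smooth solution of (\ref{eq}).
\end{cor}

Results of the type of Corollary \ref{smooth} are classical, see \cite{S1}; we include a proof.

\begin{prop}\label{bdry}
There are $\rho_0,\Lambda>0$ with the following property. Let $\rho\le\rho_0$, let $K$ be a subsolution in $B_{4\rho}(y)\subset B$ with $y\in K$, and let $T=\dist(\cdot,K)$.

(a) For every $\epsilon>0$, the function $h=\Lambda\log(T/\epsilon)$ satisfies
\[
\dv F_p(x,\nabla h)\le0\qquad\mbox{in } B_{2\rho}(y)\setminus K,\mbox{ in the sense of distributions.}
\]

(b) For every $z_0\in(0,1)$ there is $\tau>0$ such that
\[
u\le z_0\qquad\mbox{in } B_\rho(y)\cap\{T<\tau\}
\]
for every continuous $u:B_{2\rho}(y)\to[0,1]$ which vanishes on $K$ and is a smooth solution of (\ref{eq}) in $\{u>0\}$.
\end{prop}

The point of (b) is that $\tau$ does not depend on $u$. These statements are proved in sections 2 and 3. We first derive the theorem from them.

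\subsection{Proof of Theorem \ref{main}}

Suppose that $x_0\in\Omega$ lies in both closures. Then $x_0\in Z$. Let $B\Subset\Omega$ be centered at $x_0$, and put
\[
T_i=\dist(\cdot,K_i),\qquad G=B\setminus(Z\cup K_1\cup K_2).
\]

\pf{Step 1} \emph{There is a continuous function $u:B\setminus Z\to[0,1]$ which equals $0$ on $K_1$, equals $1$ on $K_2$, and is a smooth solution of (\ref{eq}) in $G$.}

Take $\epsilon_j\to0$, and define the Lipschitz functions
\[
h_j=\min\{1,\Lambda\log^+(T_1/\epsilon_j)\},\qquad
\ell_j=1-\min\{1,\Lambda\log^+(T_2/\epsilon_j)\}.
\]
Let $u_j$ minimize $\FF$ over all $v\in BV(B)$ with
\[
\min\{\ell_j,h_j\}\le v\le h_j .
\]
On any compact subset of $G$ we have $\ell_j=0$ and $h_j=1$ for large $j$. Since truncation does not increase $\FF$, $u_j$ is then a local minimizer there without constraint. A subsequence converges a.e.\ in $G$ to a local minimizer $u$, with $0\le u\le1$. By Corollary \ref{smooth}, $u$ is a smooth solution in $G$.

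Let $y\in K_1\cap B$. Choose $\rho\le\rho_0$ with $B_{4\rho}(y)\subset B\setminus(Z\cup K_2)$. For large $j$, $\ell_j=0$ in $B_{2\rho}(y)$. We claim that $u_j$ is a local minimizer, without constraint, in $D_j=B_{2\rho}(y)\cap\{T_1>\epsilon_j\}$.

Let $v-u_j$ have compact support in $D_j$, and let $h=\Lambda\log(T_1/\epsilon_j)$. As $u_j\le h$ in $D_j$, the function $(v-h)_+$ has compact support there. By Proposition \ref{bdry}(a) and the convexity of $F$,
\[
\FF(h+f)\ge\FF(h)
\]
for smooth $f\ge0$ with compact support in $D_j$, the energies being taken over $D_j$. By mollification the same holds for $f=(v-h)_+$. Thus $\FF(\max\{v,h\})\ge\FF(h)$, and so $\FF(\min\{v,h\})\le\FF(v)$. Truncating $\min\{v,h\}$ at $0$ and $1$ gives an admissible function. Hence $\FF(u_j)\le\FF(v)$, as claimed.

So $u_j$ is a smooth solution in $D_j$. Since $0\le u_j\le h_j$, it is continuous in $B_{2\rho}(y)$ and vanishes where $T_1\le\epsilon_j$. Proposition \ref{bdry}(b) applies, with $\tau$ independent of $j$. Letting $j\to\infty$, we see that $u$ extends continuously by $0$ to $K_1\cap B$. The same argument applied to $1-u_j$ shows that $u$ extends continuously by $1$ to $K_2\cap B$.

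\pf{Step 2} Let
\[
O=B\times(\tfrac14,\tfrac34),\qquad S=(Z\cap B)\times(\tfrac14,\tfrac34),
\]
and let $M$ be the part of the graph of $u$ in $O$. By Step 1, $M$ is smooth, stationary and relatively closed in $O\setminus S$. Also $\HH^{n-2}(S)<\infty$. \emph{We show that $M$ has the area growth required in Proposition \ref{rem}.} Constants may now depend on $C_0$.

Let $(\bar x,t)\in S$, and let $r<1/4$ be so small that $3r<r_0$ and $B_{3r}(\bar x)\subset B$. The set $\Gamma=(\partial K_1\cup Z)\cap\overline B_{2r}(\bar x)$ is compact, and $\HH^{n-1}(\Gamma)\le Cr^{n-1}$. Covering it by finitely many small balls, we obtain Lipschitz functions $0\le\zeta_k\le1$ which vanish near $\Gamma$, tend to $1$ off $\Gamma$, and satisfy $\int|\nabla\zeta_k|\le Cr^{n-1}$.

Let $0\le\eta\le1$ equal $1$ on $B_r(\bar x)$ and vanish outside $B_{2r}(\bar x)$, with $|\nabla\eta|\le1/r$. The function
\[
\eta\,\zeta_k\min\{2r,(t+r-u)_+\}
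\]
vanishes near $K_2$ and near $\Gamma$, so its restriction to $G$ has compact support in $G$. Testing (\ref{eq}) with it gives
\[
\int_{\{|u-t|<r\}}\eta\zeta_k\,Y\cdot\nabla u\le Cr\int|\nabla(\eta\zeta_k)|\le Cr^n .
\]
By (\ref{Y}) and Fatou's lemma, $\HH^n(M\cap\BB_r(\bar x,t))\le Cr^n$.

\pf{Step 3} Let $B'\Subset B$ be a concentric ball. By Proposition \ref{rem}, $|\nabla u|$ is bounded in $B'\cap\{3/8\le u\le5/8\}$. Let $\bar u$ be the truncation of $u$ at $3/8$ and $5/8$. It is locally Lipschitz in $B'\setminus Z$, with bounded gradient. Since $\HH^{n-1}(Z)=0$, almost every line in any given direction misses $Z$. Hence $\bar u$ is Lipschitz on $B'\setminus Z$.

But $\bar u=3/8$ on $K_1$ and $\bar u=5/8$ on $K_2$, and both sets accumulate at $x_0$. This is a contradiction. \done

\section{A gradient estimate across a singular set}

In this section $M$ is a smooth $\Psi$-stationary hypersurface in $B\times\R$. Derivatives are tangential, and $|D|$ denotes the $\HH^n$ measure of $D\subset M$.

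\subsection{A Faber--Krahn inequality}

Let $A=\nabla\nu$, and let $a$ be the restriction of $\Psi_{PP}(x,\nu)$ to the tangent space. Then $cI\le a\le CI$. The $\Psi$-mean curvature is $\tr(aA)+\sum_i\Psi_{x_ip_i}$, so
\begin{equation}\label{trace}
|\tr(aA)|\le C .
\end{equation}

Consider the linearization of the $\Psi$-mean curvature under normal variations $f\nu$. It is a symmetric operator, being a second variation at a critical point. Its principal part is $-\tr(a\nabla^2f)$. On constants, which correspond to parallel hypersurfaces, it is multiplication by $-\tr(aA^2)+O(1+|A|)$. It therefore equals $-J$, where
\begin{equation}\label{jac}
Jf=\dv(a\nabla f)+Vf,\qquad V\ge c|A|^2-C .
\end{equation}
Moreover,
\[
\dv(a\nabla f)=\tr(a\nabla^2f)+b\cdot\nabla f,\qquad |b|\le C(1+|A|).
\]
Vertical translations preserve stationarity, so $Jw=0$. If $w>0$, we may test this equation with $f^2/w$. We get $\int Vf^2\le\int a\nabla f\cdot\nabla f$, and so
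\begin{equation}\label{stab}
\int_M|A|^2f^2\le C\int_M(|\nabla f|^2+f^2)
\end{equation}
for all Lipschitz $f$ with compact support in $M$.

\begin{lem}\label{FK}
Suppose that (\ref{stab}) holds. There is a constant $c_1>0$ such that
\[
\int_Mf^2\le C\,|\{f>0\}|^{2/n}\int_M|\nabla f|^2
\]
for all Lipschitz $f\ge0$ with compact support in $M$ and $|\{f>0\}|\le c_1$.
\end{lem}

\pf{Proof} Let $D\Subset M$ be an open set with smooth boundary, and let $\lambda_1$ be the first Dirichlet eigenvalue of its Laplacian. Since $f$ may be approximated by $(f-\delta)_+$, it suffices to prove that
\begin{equation}\label{eig}
\lambda_1+1\ge c|D|^{-2/n}.
\end{equation}

Let $\beta$ be a large constant. Let $\lambda$ be the first Dirichlet eigenvalue of
\[
-\dv(a\nabla\,\cdot\,)+\beta|A|^2
\]
in $D$, with eigenfunction $\phi\ge0$ and $\max\phi=\phi(X_0)=1$. Put $v=\phi^2$. Then
\[
\tr(a\nabla^2v)=2\phi\,(\beta|A|^2\phi-\lambda\phi-b\cdot\nabla\phi)+2a\nabla\phi\cdot\nabla\phi .
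\]
By Young's inequality, we can fix $\beta$ so large that
\begin{equation}\label{sub}
\tr(a\nabla^2v)\ge-(2\lambda+C)\qquad\mbox{in } D.
\end{equation}
By (\ref{stab}), $\lambda\le C(\lambda_1+1)$.

Let $r=(\lambda+1)^{-1/2}$. For $\xi\in\BB_{r/2}(X_0)$, the maximum over $\overline D$ of
\[
v(X)-r^{-2}|X-\xi|^2
\]
is at least $3/4$. It is therefore attained at some $X\in D$ with $|X-\xi|\le r/2$. The first and second order conditions at $X$ give, for some $|s|\le r/2$,
\[
\xi=\Theta(X,s):=X-\tfrac{r^2}2\nabla v+s\nu,\qquad
N:=I+sA-\tfrac{r^2}2\nabla^2v\ge0 .
\]
The Jacobian of $\Theta$ at $(X,s)$ is $\det N$. By (\ref{trace}) and (\ref{sub}), $\tr(aN)\le C$. As $N\ge0$, this gives $\det N\le C$. The area formula now yields $r^{n+1}\le Cr|D|$. Thus $\lambda+1\ge c|D|^{-2/n}$, and (\ref{eig}) follows. \done

\subsection{De Giorgi's lemma}

The next lemma will be used twice, with $g=w$ and with $g=T$.

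\begin{lem}\label{DG}
Suppose that (\ref{stab}) holds. Let $0<r\le1$, $t>0$ and $X_0\in\R^{n+1}$. Let $g\ge0$ be locally Lipschitz on $M$, and put
\[
\psi_s=\big(t(1-|X-X_0|/r)-s\big)_+,\qquad v_s=(\psi_s-g)_+ .
\]
Assume the following.

(i) There are Lipschitz functions $0\le\zeta_k\le1$ on $M$ such that $\zeta_k\to1$ pointwise, $\int_M|\nabla\zeta_k|^2\to0$, and $\operatorname{supp}\zeta_k\cap\overline\BB_r(X_0)$ is a compact subset of $M$.

(ii) For $0\le s\le t/2$,
\[
\int_Mv_s|\nabla g|^2\le C_1(t/r)^2\int_Mv_s .
\]

\noindent Then there is $\epsilon_0>0$, depending only on $C_1$, $n$, $\Phi$ and $B$, such that
\[
|M\cap\BB_r(X_0)\cap\{g<t\}|\le\epsilon_0r^n
\]
implies $g\ge t/4$ on $M\cap\BB_{r/4}(X_0)$.
\end{lem}

\pf{Proof} Let $m(s)=|\{v_s>0\}|$, so that $m(0)\le\epsilon_0r^n$. Apply Lemma \ref{FK} to $\zeta_kv_s^{3/2}$ and let $k\to\infty$. Using (ii), $|\nabla\psi_s|\le t/r$ and $v_s\le t$, we find
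\[
\int_Mv_s^3\le Cm(s)^{2/n}\int_Mv_s|\nabla v_s|^2\le Ct^3r^{-2}m(s)^{1+2/n}.
\]
For $s'>s$ the left side is at least $(s'-s)^3m(s')$. So the numbers $m_k=r^{-n}m\big((1-2^{-k})t/2\big)$ satisfy
\[
m_{k+1}\le C8^km_k^{1+2/n}.
\]
If $\epsilon_0$ is small, $m_k\to0$. Then $g\ge\psi_{t/2}$ on $M$, and the lemma follows. \done

\subsection{Proofs of Proposition \ref{rem} and Corollary \ref{smooth}}

\pf{Proof of Proposition \ref{rem}} It is enough to bound $w$ from below near a point $X_0\in S$. Fix a small $r\le1$ with $\BB_{2r}(X_0)\Subset O$ and $|M\cap\BB_{2r}(X_0)|<\infty$.

We check (i) of Lemma \ref{DG}. The compact set $S'=S\cap\overline\BB_r(X_0)$ can be covered by finitely many arbitrarily small balls centered on it, with $\sum r_i^{n-2}$ bounded. By the area growth, there are cutoffs which vanish near $S'$, equal $1$ outside an arbitrarily small neighborhood of $S'$, and have uniformly bounded Dirichlet integrals on $M$. Choose a sequence of these, with shrinking neighborhoods, whose gradients have disjoint supports. The average $\zeta_k$ of the first $k$ of them has Dirichlet integral $O(1/k)$, and $\zeta_k\to1$ on $M$.

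We check (ii), with $g=w$. By (\ref{jac}), $-\dv(a\nabla w)\ge-Cw$. Write $v=v_s$ and test with $\zeta_k^2v^2$. On $\{v>0\}$ we have $\nabla v=\nabla\psi_s-\nabla w$, $w\le t$ and $v\le t$. Young's inequality gives
\[
\int_M\zeta_k^2v|\nabla w|^2\le C\int_M\big(v|\nabla\psi_s|^2+v^3|\nabla\zeta_k|^2+t^2v\big).
\]
Letting $k\to\infty$, we obtain (ii), with $C_1$ independent of $t$.

Since $w>0$ and the area is finite, $|M\cap\BB_r(X_0)\cap\{w<t\}|\to0$ as $t\to0$. For small $t$, Lemma \ref{DG} gives $w\ge t/4$ near $X_0$. \done

\pf{Proof of Corollary \ref{smooth}} The boundary of the subgraph of the minimizer $u$ consists of a smooth stationary hypersurface $M$ and a closed set $S$ with $\HH^{n-2}(S)=0$. On $M$ we have $w\ge0$ and $Jw=0$. So on each component either $w>0$ or $w\equiv0$.

A component with $w\equiv0$ is locally a vertical cylinder, and its projection to $\R^n$ has positive $\HH^{n-1}$ measure. It thus contains a point whose vertical line misses $S$. It then contains the whole line, which is impossible because $u$ is bounded.

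Hence $w>0$, and by Proposition \ref{rem}, $w$ is locally bounded below. This means that $u$ is locally Lipschitz. It is smooth by the De Giorgi--Nash and Schauder estimates. \done

\section{A boundary estimate at a viscosity subsolution}

This section proves Proposition \ref{bdry}, and we keep its notation. The function $T$ is locally semiconcave off $K$, and hence twice differentiable almost everywhere there. In $B_{2\rho}(y)$ we have $T<2\rho$, and nearest points of $K$ lie in $B_{4\rho}(y)$.

\subsection{The distance function}

\begin{lem}\label{dist}
If $\rho_0$ is small, then
\[
H[T]\le CT-T|\nabla^2T|\qquad\mbox{a.e. in } B_{2\rho}(y)\setminus K .
\]
\end{lem}

\pf{Proof} Let $T$ be twice differentiable at $x$. Put $t=T(x)$, $e=\nabla T(x)$ and $N=\nabla^2T(x)$. Then $Ne=0$, and $\bar x=x-te\in K$. Let $\Sigma_N$ be the matrix obtained from $N$ by replacing each eigenvalue by its sign, and let $|N|_*=N\Sigma_N$. Put $R=I+\kappa t\Sigma_N$, where $\kappa$ is a large constant and $\kappa t\le1$.

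If $\bar x+\xi\in K$, then
\[
T(x+R\xi)\le|te+\kappa t\Sigma_N\xi| .
\]
Expanding both sides in $\xi$, we get
\[
e\cdot\xi+\tfrac12Q\xi\cdot\xi\le o(|\xi|^2),\qquad Q:=RNR-\kappa^2t\Sigma_N^2\ \ge\ N+\kappa t|N|_*-\kappa^2tI .
\]
So, for each $\delta>0$, the function $e\cdot\xi+\frac12Q\xi\cdot\xi-\delta|\xi|^2$ has a local maximum on $K$ at $\bar x$. Since $K$ is a subsolution,
\[
\tr(\Phi_{pp}(\bar x,e)Q)+\sum_i\Phi_{x_ip_i}(\bar x,e)\le0 .
\]
By ellipticity, $\tr(\Phi_{pp}|N|_*)\ge c|N|$. Replacing $\bar x$ by $x$ in the coefficients, we obtain
\[
H[T](x)\le-c\kappa t|N|+C\kappa^2t+Ct(1+|N|).
\]
Now fix $\kappa$ large, and take $\rho_0\le1/(2\kappa)$. \done

Put
\[
Y_0:=\Phi_p(x,\nabla T).
\]
Together with Proposition \ref{bdry}(a) we prove that
\begin{equation}\label{calib}
\dv Y_0\le CT\qquad\mbox{in } B_{2\rho}(y)\setminus K,\mbox{ in the sense of distributions.}
\end{equation}

\pf{Proof of (\ref{calib}) and of Proposition \ref{bdry}(a)} Let $h=\gamma(T)$, with $\gamma$ smooth, increasing and concave, and let $\sigma=1/\gamma'$. Where $\sigma$ is small, (\ref{psi}) gives
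\[
F_p(x,\nabla h)=\theta Y_0,\qquad \theta=\big(1+\sigma^2/\Phi(x,\nabla T)^2\big)^{-1/2}\ge\tfrac12 .
\]
Since $Y_0\cdot\nabla T=\Phi(x,\nabla T)$, we have, almost everywhere,
\[
\dv F_p(x,\nabla h)\le\theta H[T]-c\sigma\sigma'+C_2\sigma^2(1+|\nabla^2T|).
\]
By Lemma \ref{dist}, wherever $C_2\sigma^2\le T/2$,
\begin{equation}\label{bar}
\dv F_p(x,\nabla h)\le C_3T-c\sigma\sigma' .
\end{equation}

This also holds in the sense of distributions. Indeed, $h$ is locally semiconcave and $F$ is smooth and convex in $p$. If we replace $h$ by its mollifications, the left side is locally bounded above and converges almost everywhere. So Fatou's lemma applies.

Taking $\sigma$ constant and letting it tend to $0$, we get (\ref{calib}). For $h=\Lambda\log(T/\epsilon)$ we have $\sigma=T/\Lambda$ and $\sigma\sigma'=T/\Lambda^2$. Fix $\Lambda$ so small that the right side of (\ref{bar}) is negative. Then decrease $\rho_0$ so that the conditions on $\sigma$ hold for $T<2\rho_0$. \done

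\subsection{Proof of Proposition \ref{bdry}(b)}

Let $M$ be the graph of $u$ over $\{u>0\}$. It is relatively closed in $B_{2\rho}(y)\times(0,\infty)$, and it satisfies (\ref{stab}). We regard $T$ as a function of $(x,z)$ independent of $z$, and write $\nabla_M$ for the tangential gradient.

\pf{Step 1} \emph{There is $\delta_0>0$ with the following property. Let $\psi\ge0$ be Lipschitz with compact support in $B_{2\rho}(y)\times(0,\infty)$, and let $\psi\le\delta$, $|\nabla\psi|\le\delta$, where $\delta\le\delta_0$. Then $v=(\psi-T)_+$ satisfies}
\begin{equation}\label{cacc}
\int_Mv|\nabla_MT|^2\le C\delta^2\int_Mv .
\end{equation}

Let $e=(\nabla T,0)$, and consider the vector fields
\[
\YY=\Psi_P(x,\nu),\qquad \YY_0=\Psi_P(x,e)=(Y_0,0),
\]
both independent of $z$. The horizontal part of $\YY$ is $Y$. Put
\[
U=\{(x,z):0<z<u(x),\ v(x,z)>0\},\qquad f(x)=\int_0^{u(x)}v(x,z)\,dz .
\]
Then $f\ge0$ is Lipschitz, with compact support in $\{u>0\}$. Differentiating $f$, and using $v(x,u(x))=\int_0^{u(x)}v_z\,dz$, we find
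\[
\int Y\cdot\nabla f\,dx=\int_Mv\,\YY\cdot\nu+\int_U\YY\cdot(\nabla\psi-e).
\]
The same identity holds for $Y_0$ and $\YY_0$. Let $|U|$ be the volume of $U$. In $U$ we have $T\le\delta$ and $v\le\delta$. So (\ref{eq}) and (\ref{calib}) give
\[
\int Y\cdot\nabla f=0,\qquad \int Y_0\cdot\nabla f\ge-C\int Tf\ge-C\delta^2|U| .
\]

Since $\YY_0\cdot e=\Psi(x,e)\ge c$, the second relation implies, for small $\delta_0$,
\begin{equation}\label{vol}
|U|\le C\int_Mv .
\end{equation}
Subtracting the second relation from the first, we obtain
\[
\int_Mv\,(\YY-\YY_0)\cdot\nu+\int_U\big[(\YY_0-\YY)\cdot e+(\YY-\YY_0)\cdot\nabla\psi\big]\le C\delta^2|U| .
\]
By (\ref{ell}), both $(\YY-\YY_0)\cdot\nu$ and $(\YY_0-\YY)\cdot e$ are at least $c|\nu-e|^2$. Also $|\YY-\YY_0|\le C|\nu-e|$. So the bracket is at least $-C\delta^2$, and
\[
\int_Mv|\nu-e|^2\le C\delta^2|U| .
\]
As $|\nabla_MT|\le|\nu-e|$, this and (\ref{vol}) prove (\ref{cacc}).

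\pf{Step 2} \emph{As $t\to0$, uniformly in $u$,}
\begin{equation}\label{small}
\HH^n\big(M\cap(B_{5\rho/4}(y)\times(z_0/4,2))\cap\{T<t\}\big)\to0 .
\end{equation}

In this step constants may depend on $\rho$ and $z_0$, but not on $u$. Test (\ref{eq}) with $(u-\delta)_+$ times a cutoff, and let $\delta\to0$. By (\ref{Y}), the area of $M$ over $B_{7\rho/4}(y)$ is at most $C$.

Let $D=B_{3\rho/2}(y)\times(z_0/4,2)$. Let $\chi$ be a cutoff equal to $1$ on $D$, with compact support in $B_{7\rho/4}(y)\times(0,3)$. For small $t$, (\ref{cacc}) with $\psi=t\chi$ gives
\[
\int_{M\cap D\cap\{T<t/2\}}|\nabla_MT|^2\le Ct^2 .
\]
For a large integer $k$, let $g_k$ equal $1$ where $T\le2^{-2k}$, vanish where $T\ge2^{-k}$, and be linear in $\log T$ in between. Summing over $k$ dyadic ranges of $T$, we get
\begin{equation}\label{log}
\int_{M\cap D}|\nabla_Mg_k|^2\le C/k .
\end{equation}

Let $\eta(x)$ be a cutoff equal to $1$ on $B_{5\rho/4}(y)$ and supported in $B_{3\rho/2}(y)$. Test (\ref{eq}) with $\eta g_k(u-z_0/4)_+$. By (\ref{Y}),
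\[
\int_{\{u>z_0/4\}}\eta g_kW\,dx\le C\big|B_{2\rho}(y)\cap\{0<T<2^{-k}\}\big|
+C\int_{\{u>z_0/4\}}\eta\,|Y\cdot\nabla g_k|\,dx .
\]
The first term on the right is independent of $u$ and tends to $0$. For the second, note that the vector $(Y,Y\cdot\nabla u)$ is tangent to $M$ and has length at most $CW$. Hence $|Y\cdot\nabla g_k|\le CW|\nabla_Mg_k|$. By (\ref{log}) and the area bound, the second term is at most $Ck^{-1/2}$. This proves (\ref{small}).

\pf{Step 3} Let $r=\min\{\rho,z_0\}/8$. Suppose that $x\in B_\rho(y)$ and $u(x)>z_0$, and let $X_0=(x,u(x))$. Then
\[
\overline\BB_r(X_0)\subset B_{5\rho/4}(y)\times(z_0/4,2).
\]
We apply Lemma \ref{DG} with $g=T$ and $\zeta_k\equiv1$. For $t\le\delta_0r$, hypothesis (ii) is (\ref{cacc}). By (\ref{small}), the measure condition holds for some such $t$, which is independent of $u$ and $x$. Hence $T(x)\ge t/4$, and we may take $\tau=t/4$. \done

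The proof of Theorem \ref{main} is now complete.

\section{Strong maximum principle for singular hypersurfaces}

\subsection{The main statement}

\begin{definition}
A relatively closed set $\Sigma\subset\Omega$ is a singular stationary hypersurface if it is the disjoint union of a relatively closed set $\sing\Sigma$ of locally finite $\HH^{n-3}$ measure and a smooth embedded stationary hypersurface $\reg\Sigma$ which is dense in $\Sigma$, and if $r^{1-n}\HH^{n-1}(\Sigma\cap B_r(x))$ is bounded for small $r$, locally uniformly in $x$.
\end{definition}

We call $E$ a \emph{minimizer} if it locally minimizes the $\Phi$-perimeter. By \cite{SSA}, $\partial E$ is then a singular stationary hypersurface.

\begin{thm}[Strong maximum principle]\label{SMP}
Let $\Sigma$ be a singular stationary hypersurface in $\Omega$.

(a) Every point of $\Sigma$ has a neighborhood which meets only one component of $\reg\Sigma$. Thus the components of $\Sigma$ are the closures of those of $\reg\Sigma$.

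(b) Let $K$ be either a subsolution in $\Omega$ or another singular stationary hypersurface. Suppose that, near each point of $\reg\Sigma$, $K$ lies in one of the two closed sides of $\Sigma$. Then $K$ contains every component of $\Sigma$ which it meets.
\end{thm}

We need the fact that a subsolution cannot be too small.

\begin{lem}\label{thick}
If $K$ is a subsolution in $\Omega$ and $y\in K$, then $\HH^{n-1}(K\cap B_r(y))>0$ for all $r>0$.
\end{lem}

\pf{Proof} Suppose not, and take $\rho$ small. Since $Y_0$ is bounded, (\ref{calib}) extends across the $\HH^{n-1}$-null set $K$ to all of $B_{2\rho}(y)$. Test it with $(\psi-T)_+$, where $\psi=\delta(\rho-|x-y|)_+$. We obtain
\[
\int_{\{T<\psi\}}\big(\Phi(x,\nabla T)-Y_0\cdot\nabla\psi\big)\le C\delta^2|\{T<\psi\}| .
\]
The integrand is at least $c-C\delta$, and $\{T<\psi\}$ is a neighborhood of $y$. For small $\delta$ this is impossible. \done

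\pf{Proof of Theorem \ref{SMP}} (a) If the statement fails at $x$, the components of $\reg\Sigma$ can be divided into two families, each accumulating at $x$. The unions of the two families are disjoint subsolutions in $\Omega\setminus\sing\Sigma$. This contradicts Theorem \ref{main}, applied near $x$.

(b) Let $Z=\sing\Sigma$ in the first case and $Z=\sing\Sigma\cup\sing K$ in the second. Then $K\setminus Z$ is a subsolution in $\Omega\setminus Z$. It is dense in $K$; in the first case this follows from Lemma \ref{thick}.

\medskip\noindent{\bf Claim.} $K\cap(\Sigma\setminus Z)$ is open in $\Sigma\setminus Z$.

\medskip
Take a point of this set as origin. In suitable coordinates, locally, $\Sigma=\{x_n=v(x')\}$ and $K\subset\{x_n\ge v(x')\}$. Let $Q[f]$ be the value of $H[f(x')-x_n]$ on the graph of $f$. This is a smooth elliptic operator, and $Q[v]=0$. If $\beta$ is large and then $\delta$ is small, the function $\bar v=v+\delta(1-\beta|x'|^2)$ satisfies $\bar v>v$ and $Q[\bar v]\le0$ in $\{|x'|<(4\beta)^{-1/2}\}$. In this ball put
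\[
u(x')=\min\big\{\bar v(x'),\ \inf\{x_n:(x',x_n)\in K\}\big\},
\]
where only the part of $K$ near the origin is used. Then $u$ is lower semicontinuous, $Q[u]\le0$ in the viscosity sense, $u\ge v$, and $u(0)=v(0)$. By the theorem of \cite{CLN} quoted in the introduction, $u\equiv v$. The claim follows.

Let $\Sigma'$ be a component of $\reg\Sigma$. Since $\HH^{n-2}(Z)=0$, the set $\Sigma'\setminus Z$ is connected and dense in $\Sigma'$. By the claim, it is either contained in $K$ or disjoint from $K$. In the first case $\overline{\Sigma'}\subset K$. In the second case Theorem \ref{main}, applied locally to $\Sigma'\setminus Z$ and $K\setminus Z$, shows that $\overline{\Sigma'}\cap K=\emptyset$. In view of (a), this proves (b). \done

\subsection{Minimizers}

Applying Theorem \ref{SMP}(b) in both directions, we obtain Simon's theorem \cite{S2} for every $\Phi$.

\begin{cor}\label{simon}
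Let $E_1\subset E_2$ be minimizers in $\Omega$. If $x\in\partial E_1\cap\partial E_2$, then the components of $\partial E_1$ and $\partial E_2$ through $x$ coincide.
\end{cor}

The next result was proved by Sternberg, Williams and Ziemer \cite{SWZ} for the Dirichlet problem with the area integrand. For general $\Phi$ it was proved in \cite{JMN} when $n\le3$. We follow their argument, using Corollary \ref{simon}.

\begin{cor}\label{least}
Let $\Omega$ be bounded, with $\R^n\setminus\Omega$ connected. Let $u$ be a bounded local minimizer of $\int\Phi(x,Du)$ in $\Omega$ which has an essential limit at every point of $\partial\Omega$. Then $u$ has a continuous representative.
\end{cor}

\pf{Proof} By the coarea formula and compactness, all the sets $E_t=\{u>t\}$ are minimizers. Suppose that the essential upper and lower limits of $u$ differ at $x\in\Omega$. Then $x\in\partial E_s\cap\partial E_t$ for some $s<t$. By Corollary \ref{simon}, these two boundaries share a component $\Sigma'$. The essential oscillation of $u$ is at least $t-s$ near every point of $\Sigma'$. So $\Sigma'$ does not accumulate at $\partial\Omega$, and it is compact.

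By Theorem \ref{SMP}(a), $\Sigma'$ is open and closed in $\partial E_s$. The restriction of $D\mathbf 1_{E_s}$ to $\Sigma'$ is therefore curl free, and equals $Df$ for some $f\in BV(\R^n)$ with compact support. As $\R^n\setminus\Omega$ is connected, the support of $f$ lies in $\Omega$. Then $\mathbf 1_{E_s}-f$ has less energy than $\mathbf 1_{E_s}$ near this support. By the coarea formula, this contradicts the minimality of $E_s$. \done

Finally we extend to all integrands the indecomposability theorem of Bombieri and Giusti \cite{BG}.

\begin{cor}
Let $\Phi$ be independent of $x$, and let $E$ be a minimizer in $\R^n$. Then $\reg\partial E$ is connected.
\end{cor}

\pf{Proof} By Theorem \ref{SMP}(a) it suffices to show that $\partial E$ is connected. Suppose it has two components $\Sigma',\Sigma''$. As above, the restriction of $D\mathbf 1_E$ to $\Sigma'$ is the gradient of a function. This function is a local minimizer, since any improvement of it would improve $\mathbf 1_E$. A nontrivial superlevel set of it is a minimizer $E'$ with $\partial E'\subset\Sigma'$. Define $E''$ in the same way.

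Along a sequence $R_j\to\infty$, the sets $E/R_j$, $E'/R_j$, $E''/R_j$ converge to minimizers $E_\infty$, $E'_\infty$, $E''_\infty$. Their $\Phi$-perimeter measures converge too, to limits satisfying
\[
\mu'+\mu''\le\mu .
\]
So $\partial E'_\infty$ and $\partial E''_\infty$ lie in $\partial E_\infty$. By the density estimates both contain $0$. By Theorem \ref{SMP}(b), both contain the component of $\partial E_\infty$ through $0$. On that component $\mu'=\mu''=\mu$, a contradiction. \done

\end{document}
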